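\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\e}{\epsilon}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\LL}{\mathsf L}
\newcommand{\RR}{\mathsf R}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title[Leaving the Edwards--Wilkinson class]{Leaving the Edwards--Wilkinson class: weak KPZ universality for monotone growth with space-time correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

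\begin{document}
\maketitle

\begin{abstract}
We prove the weak KPZ universality conjecture, in its renormalization group form, for monotone, reflection-symmetric, nearest-neighbor growth models in $d=1$, driven by a space-time correlated environment and a Gaussian thermal noise. Take any such model whose fluctuations are Edwards--Wilkinson (EW), with some polynomial rate. We show that each model in a fixed neighborhood of it is either EW as well or has a finite crossover scale, and that the KPZ equation always emerges when this scale diverges. We assume no Hopf--Cole transform, invariant measure or conservation law, and the microscopic nonlinearity need not tend to zero. The models with infinite crossover scale separate the two signs of the KPZ coefficient, and they include every nearby model with up-down symmetry.
\end{abstract}

\section{Introduction}

A growing one-dimensional interface is expected to behave in one of two ways on large scales. In the Edwards--Wilkinson (EW) class its fluctuations are Gaussian and of order $t^{1/4}$. In the Kardar--Parisi--Zhang (KPZ) class they are of order $t^{1/3}$. The \emph{weak KPZ universality conjecture} asserts that the passage from the first behavior to the second is always described by
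\begin{equation}\label{kpz}\tag{KPZ}
\partial_t\mathfrak h=\nu\,\partial_x^2\mathfrak h+\lambda(\partial_x\mathfrak h)^2+\sigma\dot W,
\end{equation}
where $\dot W$ is space-time white noise. In renormalization group language, \eqref{kpz} should be the only trajectory leading out of the EW fixed point. See \cite{CQR,HQ,Hai}.

So far the conjecture has been verified one family of models at a time. Our starting point is the work of Parekh \cite{Par} on directed polymers in an environment correlated in space and time. He identifies the limit through its moments, and points out that this ties the method to linear equations. We prove a statement which refers to no particular model: \emph{near any EW model, the only other behavior that can first appear is \eqref{kpz}.} Our hypothesis is also phrased through moments, but it involves only the mean and covariance of the height, together with two rough bounds.

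Fix $M\in\mathbb N$ and $B>0$. Let $(\zeta_{t,x})_{(t,x)\in\mathbb Z^2}$ be IID with an arbitrary fixed law, and define \textbf{the environment} by $\omega_{t,x}:=(\zeta_{t-i,x+j})_{0\le i\le M,\,|j|\le M}$. Let $(\xi_{t,x})$ be independent standard Gaussians, independent of $\zeta$. A \textbf{growth rule} $\Phi$ defines a height function through
\begin{equation}\label{model}
h_{t+1}(x)=h_t(x)+\Phi\big(h_t(x-1)-h_t(x),\,h_t(x+1)-h_t(x),\,\omega_{t,x}\big)+\xi_{t,x}.
\end{equation}

\begin{ass}\label{ass}
The function $\Phi(u,u',\omega)$ is measurable, and has a gradient in $(u,u')$ which is Lipschitz uniformly in $\omega$. Moreover:
\begin{enumerate}
\item (Monotonicity.) $0\le\partial_u\Phi,\ \partial_{u'}\Phi\le\frac14$.
\item (Bounded disorder.) $|\Phi(0,0,\omega)|\le B$ and $|\Phi(u,u',\omega)-\Phi(u,u',\omega')|\le B$.
\item (Reflection symmetry.) $\Phi(u,u',\omega)=\Phi(u',u,\check\omega)$, where $\check\omega$ is $\omega$ with $j$ replaced by $-j$.
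\end{enumerate}
\end{ass}

We give the set of rules the topology of convergence of $\Phi$ and its gradient, locally uniformly in $(u,u')$ and uniformly in $\omega$. Let $\F_t$ be generated by the initial profile and the noise $(\zeta,\xi)$ at times before $t$. Lattice functions are extended to $\mathbb R$ using the nearest integer. Put $P_t:=e^{\nu t\partial_x^2}$, let $\mathsf p_t$ be its kernel, and let $\mathsf C_t(y):=\int_0^t\mathsf p_{2s}(y)ds$.

An infinitesimal step in the initial profile is transported by the \textbf{second class particle} $Q_t$, started at $0$ unless stated otherwise. Given the noise, it jumps from $x$ to $x-1$ with probability $\partial_{u'}\Phi$ evaluated at site $x$, and to $x+1$ with probability $\partial_u\Phi$ evaluated at site $x+1$. Finally let
\[
\LL(t):=\exp(\log^{1/2}t),\qquad \Lambda(t):=\exp(\log^{1/3}t).
\]

\begin{defn}\label{EW}
A rule is \textbf{EW}, with coefficients $c\in\mathbb R$ and $\nu,\sigma>0$, if there is $\kappa>0$ with the following property. For all large $t$ and all initial profiles with $|h(x)-h(y)|\le|x-y|^{1/2+\kappa}+t^\kappa$, conditionally on $\F_0$,
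\begin{gather*}
|\E h_t(0)-P_th(0)-ct|\le t^{1/4-\kappa},\qquad \sup_y|\Cov(h_t(0),h_t(y))-\sigma^2\mathsf C_t(y)|\le t^{1/2-\kappa},\\
\PP\Big(\max_{s\le t,\,|x|\le2t}|h_s(x)-P_sh(x)-cs|>\LL(t)t^{1/4}\Big)\le\tfrac14,\qquad
\PP\Big(\max_{s\le t}|Q_s|>\Lambda(t)t^{1/2}\Big)\le\tfrac14 .
\end{gather*}
\end{defn}

The first line says that the mean and covariance approach those of \eqref{kpz} with $\lambda=0$, at some polynomial rate. The second line says that heights and information spread on the expected scales, up to subpolynomial factors.

For $N\to\infty$, call deterministic initial data $h_0=h_0^N$ \textbf{admissible} if
\begin{itemize}
\item $|h_0(x)-h_0(y)|\le N^{o(1)}|x-y|^{1/2}$ for $|x|,|y|\le N^2$, and
\item $N^{-1/4}h_0(N^{1/2}x)$ is bounded by $C(1+|x|)$ and converges locally uniformly to a continuous function $\mathfrak h_0$.
\end{itemize}
Solutions of \eqref{kpz} are understood in the Hopf--Cole sense \cite{BG}.

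\begin{thm}\label{mr}
Let $\Phi_*$ be any EW rule. There are a neighborhood $\mathcal U$ of $\Phi_*$ and functions $\lambda:\mathcal U\to\mathbb R$ and $\nu,\sigma:\mathcal U\to(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(a)] Let $\Phi_k\in\mathcal U$ and $N_k\to\infty$. Suppose that
$\big(N_k^{1/4}\lambda(\Phi_k),\nu(\Phi_k),\sigma(\Phi_k)\big)\to(\bar\lambda,\bar\nu,\bar\sigma)$ with $\bar\lambda\in\mathbb R$.
Then there are constants $c_k$ such that, for all admissible data, the solutions of \eqref{model} with rule $\Phi_k$ satisfy
\[
N_k^{-1/4}\big(h_{\lfloor N_kt\rfloor}(N_k^{1/2}x)-c_k\lfloor N_kt\rfloor\big)\longrightarrow\mathfrak h(t,x)
\]
in law, locally uniformly on $[0,\infty)\times\mathbb R$. Here $\mathfrak h$ solves \eqref{kpz} with coefficients $(\bar\nu,\bar\lambda,\bar\sigma)$ and initial condition $\mathfrak h_0$.
\item[(b)] If $\lambda(\Phi)=0$, then $\Phi$ is EW with coefficients $\nu(\Phi),\sigma(\Phi)$, and the three functions are continuous at $\Phi$. The sets $\{\lambda>0\}$ and $\{\lambda<0\}$ are open.
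\item[(c)] We have $\lambda(\Phi_*)=0$. We also have $\lambda(\Phi)=0$ for every $\Phi\in\mathcal U$ whose dynamics is invariant in law under $h\mapsto-h$, up to a constant speed.
\end{enumerate}
\end{thm}

Thus $\lambda(\Phi)^{-4}\in(0,\infty]$ is the crossover time of $\Phi$, and part (a) identifies every scaling limit up to that time. Taking $N_k=\lambda(\Phi_k)^{-4}$ gives the following.

\begin{cor}[Weak universality]\label{cor}
Let $\Phi_k$ be any sequence of rules converging to an EW rule with coefficients $\nu_*,\sigma_*$. Then $\lambda_k:=\lambda(\Phi_k)\to0$. If $\lambda_k=0$, then $\Phi_k$ is EW. Along the remaining indices, and for admissible data,
\[
\lambda_k\big(h_{\lfloor\lambda_k^{-4}t\rfloor}(\lambda_k^{-2}x)-c_k\lfloor\lambda_k^{-4}t\rfloor\big)
\]
converges to the solution of \eqref{kpz} with coefficients $(\nu_*,1,\sigma_*)$, provided its values at $t=0$ converge.
\end{cor}

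\subsection{Examples and context}

Every linear rule $\Phi=\nu(u+u')+V(\omega)$ satisfying Assumption \ref{ass} with $\nu>0$ is EW, by the local CLT and standard moment bounds. The theorem therefore applies unconditionally on an open set of rules. In this set the nonlinearity may be non-conservative, and may be coupled to the environment in an arbitrary way. For instance, (b) and (c) show that
\[
h_{t+1}=h_t+\tfrac18\Delta h_t+\varepsilon\tanh(\Delta h_t)+\xi
\]
is EW for each small \emph{fixed} $\varepsilon$, where $\Delta$ is the lattice Laplacian. Corollary \ref{cor} then applies to every way of perturbing this nonlinear model.

We check at the end of Section 6 that $\lambda$ takes both signs near the linear rule $\frac18(u+u')$. By (b), every continuous path in $\mathcal U$ joining the two signs contains an EW rule, whether or not it has any up-down symmetry. By (a), the KPZ equation appears as one approaches the first such rule along the path. Sign changes of $\lambda$ of this kind were discussed in the physics literature by Krug and Spohn \cite{KS}.

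Let us compare with earlier work. The derivations of \eqref{kpz} known to us use one of three structures.
\begin{itemize}
\item The first is an exact or approximate microscopic Hopf--Cole transform, as in \cite{BG,AKQ,Par}.
\item The second is an explicit family of invariant measures. It underlies the energy solution method \cite{GJ,GP,DGP}. It also underlies the work of Yang \cite{Yang}, who treats nonlinear smoothing on the whole line and out of equilibrium.
\item The third is a vanishing perturbation of a linear equation. This is the setting of Hairer--Quastel \cite{HQ}, Hairer--Shen \cite{HS}, Hairer--Xu \cite{HX} and Kong--Wang--Xu \cite{KWX}. It also covers the weak noise results for general lattice rules of Adhikari--Chatterjee \cite{AC} and Liu--Luo--Wu--Zong \cite{LLWZ}, whose models are the closest to \eqref{model}.
\end{itemize}
In each case the perturbation has a prescribed form, from which the crossover scale is read off. Theorem \ref{mr} assumes none of these structures, and the scale is an output of the proof. We know of no earlier theorem in which both the base model and the perturbation are arbitrary in this sense.

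There are limitations. We get no closed formula for $\lambda$, and we say nothing about times much larger than $\lambda^{-4}$. We need the thermal noise $\xi$, so particle systems are not covered. We also use reflection symmetry. Without it one meets the shear of \cite{HS,Par}, and more seriously the marginal term $(\partial_xh)^3$, which is expected to cause logarithmic corrections \cite{DS} and would then make the dichotomy false as stated. For these reasons our theorem does not contain the one in \cite{Par}.

\subsection{Method of proof}

We compare the dynamics over a time $T$ with the deterministic equation $\partial_th=c+\nu\partial_x^2h+\nu\theta(\partial_xh)^2$. We show that a polynomially small discrepancy at time $T$ becomes smaller at time $T^{1+a}$, once $(c,\theta,\nu,\sigma)$ are adjusted. Either this goes on forever and the rule is EW, or $|\theta|T^{1/4}$ becomes too large. In the second case the discrepancy is by then small enough to pass directly to \eqref{kpz}.

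The improvement comes from a Boltzmann--Gibbs principle that uses no invariant measure. Up to a rapidly decaying error, a local observable acts like a combination of $1$, $(\partial_xh)^2$ and $\partial_x^2h$. The difficulty is that we know only the \emph{size} of the discrepancy, whereas we need its modulus of continuity. Monotonicity supplies this, because a bounded perturbation stays bounded and can be absorbed into $\xi$ at a cost that is of order one on every scale.

The multiscale induction is in the spirit of Avellaneda--Lin \cite{AL} and Bricmont--Kupiainen \cite{BK}. For a different renormalization group treatment of \eqref{kpz}, see \cite{KM}. The second order Boltzmann--Gibbs principle in equilibrium is due to Gon\c calves and Jara \cite{GJ}. We also borrow the Bismut--Elworthy--Li formula \cite{EL} and the steepness comparison of Kolmogorov, Petrovskii and Piskunov \cite{KPP}.

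\medskip\noindent\textbf{Outline.} Section 2 states the renormalization step. Section 3 contains a priori estimates, and Section 4 the Boltzmann--Gibbs principle. We prove the renormalization step in Section 5 and Theorem \ref{mr} in Section 6.

\section{Flat rules and the renormalization step}

The difference $w$ of two solutions with the same noise satisfies
\begin{equation}\label{lin}
w_{t+1}(x)=w_t(x)+a_t^-(x)\big(w_t(x-1)-w_t(x)\big)+a_t^+(x)\big(w_t(x+1)-w_t(x)\big),
\end{equation}
with $a^\pm_t\in[0,\frac14]$. So does the derivative of a solution with respect to its initial profile. We use three consequences.
\begin{itemize}
\item The dynamics is monotone, contracts the sup norm, and propagates at speed at most one.
\item For the derivative with $w_0=\mathbf 1_{(y,\infty)}$, taking differences in \eqref{lin} shows that $w_t(x)$ is the probability, given the noise, that the particle started at $y$ has $Q_t<x$. Hence tail bounds on $Q$ bound the influence of distant sites.
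\item \emph{Single crossing is preserved}: if $w_t\ge0$ on $(-\infty,k]$ and $w_t\le0$ on $(k,\infty)$, then the same holds at time $t+1$ for some $k'$. Indeed, it could only fail if $w_{t+1}(k)<0<w_{t+1}(k+1)$. This would force both $|w_t(k+1)|>2w_t(k)$ and $w_t(k)>2|w_t(k+1)|$.
\end{itemize}

Fix $\Phi_*$, with coefficients $(c_*,\nu_*,\sigma_*)$ and exponent $\kappa_*$. Put $\kappa:=\frac12\min(\kappa_*,\frac1{10})$. Choose
\[
0<\alpha\ll a\ll b\ll\kappa,\qquad \gamma:=\tfrac12+\alpha,
\]
where each of $\alpha,a,b$ is a sufficiently small absolute multiple of the next exponent. Define the convex classes
\[
\C(A,\varphi):=\{h:|h(x)-h(y)|\le A|x-y|^\gamma+\varphi\text{ for all }x,y\in\mathbb Z\},\qquad A_T:=1+1/\log T.
\]
By inf-convolution, every $h\in\C(A,\varphi)$ is within $\varphi$ of $\C(A,0)$ in the sup norm $\|\cdot\|$.

Parameters $\pi=(c,\theta,\nu,\sigma)$ will always lie in a small fixed ball around $(c_*,0,\nu_*,\sigma_*)$. Put
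\[
S_th:=ct+\theta^{-1}\log P_te^{\theta h},
\]
with the obvious meaning when $\theta=0$. This semigroup is monotone and commutes with translations and with adding constants. It therefore contracts the sup norm and preserves each $\C(A,\varphi)$.

The derivative of $S_th(x)$ in $h$ is the probability measure $\mu_x(dy)\propto\mathsf p_t(x-y)e^{\theta h(y)}dy$. Suppose that $h$ and $h'$ both satisfy $|\theta||h(x)-h(y)|\le D(1+|x-y|/\sqrt t)$, with $D\ge1$. Then $\int|y-x|\mu_x(dy)\le CD\sqrt t$ along the segment between them, and so
\begin{equation}\label{Sgrad}
\|\partial_x(S_th-S_th')\|\le CD\,t^{-1/2}\|h-h'\|.
\end{equation}
If $D$ is bounded, then $\mu_x$ also obeys Gaussian upper bounds.

Fix a smooth $\phi$ with $\frac14\le\phi'\le4$, equal to $e^z-1$ on $[-1,1]$ and affine on each side of $[-2,2]$. Let $\phi_\theta(y):=\phi(\theta y)/\theta$, and define the \textbf{residual}
\[
r_t(h)(x):=\E\big[\phi_\theta(h_t(x)-S_th(x))\,\big|\,\F_0\big].
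\]
Fix a large $t_0$ from which on the bounds of Definition \ref{EW} hold for $\Phi_*$, for all data in $\C(2,t^\alpha)$.

\begin{defn}
A rule is \textbf{flat at scale $T$ with parameters $\pi$} if $|\theta|\le T^{-1/4-b/2}$ and the following hold conditionally on $\F_0$.
\begin{enumerate}
\item[(M)] For $t\le T$ and $h\in\C(A_T,T^\alpha)$, we have $|r_t(h)(0)|\le T^{1/4-\kappa}$.
\item[(V)] For the same $t$ and $h$, and all $y$, we have $|\Cov(h_t(0),h_t(y))-\sigma^2\mathsf C_t(y)|\le T^{1/2-b/4}$.
\item[(B)] For each $t\in[t_0,T]$ there are parameters with $|\theta|\le t^{-\gamma/2}$, whose semigroup we denote by $S^{(t)}$, such that for $h\in\C(A_T,t^\alpha)$,
\[
\PP\Big(\max_{s\le t,\,|x|\le 2t}|h_s(x)-S^{(t)}_sh(x)|>\LL(t)t^{1/4}\Big)\le\tfrac12 .
\]
\item[(L)] For $t\in[t_0,T]$ and $h\in\C(A_T,t^\alpha)$, we have $\PP(\max_{s\le t}|Q_s|>\Lambda(t)t^{1/2})\le\frac12$.
\end{enumerate}
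\end{defn}

\begin{prop}[Renormalization step]\label{step}
Let $T$ be large and $K:=\lceil T^a\rceil$. Suppose $\Phi$ is flat at scale $T$ with parameters $\pi$, and that $|\theta|\le T^{-1/4-b}$. Then $\Phi$ is flat at scale $KT$, with parameters $\pi'$ that depend continuously on $(\Phi,\pi)$ and satisfy
\begin{equation}\label{incr}
T^{3/4}|c'-c|+T^{1/4}|\theta'-\theta|+|\nu'-\nu|\le T^{-\kappa/2},\qquad|\sigma'^2-\sigma^2|\le T^{-b/8}.
\end{equation}
For $t\in(T,KT]$, the events in (B) and (L) have probability at most $\frac14$, even with the thresholds halved, and one may take $S^{(t)}=S$.
\end{prop}

\noindent\textbf{Conventions.} In Sections 3 to 5 we consider an arbitrary sequence of rules that are flat at scales $T\to\infty$, so all estimates are uniform. Times never exceed $T^{1+\kappa/2}$. By the finite speed of propagation and the Gaussian tails of $\mathsf p_t$, we may make the noise and the profiles periodic with period $4T^2$. Profiles are periodized by reflection, which preserves $\C(A,\varphi)$.

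An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-T^{-D}$ for every $D$ and all large $T$. A quantity is \emph{negligible} if for every $D$ it is at most $T^{-D}$ w.o.p. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le T^{C\alpha}Y$ w.o.p.\ for some $C$ that does not depend on $\alpha,a,b$. A bound $T^{o(1)}$ means that for every $\e>0$ the bound $T^\e$ holds w.o.p.

Comparison with constant data gives
\begin{equation}\label{crude}
|h_t(x)-h(x)|\le\max_{|y-x|\le t}|h(y)-h(x)|+t\,(B+\max|\xi|).
\end{equation}
So the quantities below have moments bounded by powers of $T$, and bounds that hold w.o.p.\ pass to conditional expectations. We use this without comment.

Put $A':=A_{KT}$, so that $A_T-A'\asymp1/\log T$. Let $\mathcal R_\e:=\C(A'+\e/\log T,\,T^\e)$. An $\F_0$-measurable profile is \textbf{regular} if its increments have moments bounded by powers of $T$, and for every $\e>0$ it lies in $\mathcal R_\e$ w.o.p. We let $\F_0$ contain any randomness independent of the future noise, so that results about regular data can be applied from any starting time.

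Regular profiles form a convex set. This set is stable under adding a function whose H\"older-$\frac12$ constant is $T^{o(1)}$. We also use the following principle.
\begin{equation}\label{diag}
\parbox{0.85\textwidth}{If an event holds w.o.p.\ for all regular data, then for each $D$ there is $\e>0$ such that it has probability at least $1-T^{-D}$ for all data in $\mathcal R_\e$.}
\end{equation}
Otherwise a diagonal sequence of counterexamples would be regular.

\section{Regularity and locality}

Throughout this section $\e>0$ is fixed and arbitrarily small.

\begin{lem}\label{tails}
Let $T^\e\le t\le T$ and $h\in\C(A_T,0)$. Then w.o.p.\ $\max_{s\le t}\|h_s-S^{(t)}_sh\|\le\LL(t)t^{1/4}\log^3T$.
\end{lem}

\begin{proof}
It suffices to bound the difference at the origin. Run the dynamics until the first time $s$ at which the threshold in (B) is exceeded. Then restart it, with the same noise, from $S^{(t)}_sh\in\C(A_T,0)$, and repeat. By (B), each run reaches time $t$ with conditional probability at least $\frac12$. So w.o.p.\ there are at most $\log^2T$ restarts.

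One step of the dynamics moves $S^{(t)}_sh$ by $O(\log T)$ w.o.p. Each restart therefore changes the profile by at most $\LL(t)t^{1/4}+O(\log T)$ inside the backward light cone of $(t,0)$. By contraction these changes at most add up.
\end{proof}

Contraction alone would let small-scale roughness accumulate. The next lemma shows that it heals.

\begin{lem}[Healing]\label{heal}
Let $T^\e\le\tau\le T$ and $A\le\frac12(A'+A_T)$. There is a deterministic $\tau'\le2\tau$ such that for $h\in\C(A,\tau^{1/4+\alpha/8})$, w.o.p.\ $h_{\tau'}\in\C(A+T^{-\e\alpha/5},T^\e)$.
\end{lem}

\begin{proof}
We show that w.o.p.
\begin{equation}\label{onestep}
h_\tau\in\C\big(A+\tau^{-\alpha/4},\,\tau^{1/4+\alpha/16}\big).
\end{equation}
The lemma follows by iterating this with $\tau$ replaced by $\lceil\tau^{(4+\alpha)/(4+2\alpha)}\rceil$, until the time scale drops below $T^\e$. This takes a bounded number of steps.

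Write $S=S^{(\tau)}$ and $\varphi=\tau^{1/4+\alpha/8}$. Choose $\bar h\in\C(A,0)$ with $\|h-\bar h\|\le\varphi$. Let $H^z$ be the solution started from $\bar h-2\varphi$ on $(-\infty,z]$ and $\bar h+2\varphi$ on $(z,\infty)$.

The step in $H^z_0$ lies between two linear ramps of width $\ell=\tau^{1/2-\alpha/4}$. The ramps have H\"older-$\gamma$ constant $4\varphi\ell^{-\gamma}\le\tau^{-\alpha/5}$, so Lemma \ref{tails} applies to $\bar h$ plus either ramp. Since $\mu_x$ has density at most $C\tau^{-1/2}$, the images of these two profiles under $S_\tau$ differ by at most $C\varphi\ell\tau^{-1/2}\le\tau^{1/4}$. By monotonicity,
\[
H^z_\tau=S_\tau H^z_0+O(\tau^{1/4}T^{o(1)}).
\]

Fix $x<y$. The value $H^z_\tau(x)$ exceeds $h_\tau(x)$ for $z<x-\tau$, and is smaller than it for $z\ge x+\tau$. Choose $z$ with $H^{z+1}_\tau(x)\le h_\tau(x)<H^z_\tau(x)$. The difference $h-H^z_0$ has a single crossing, so $h_\tau(y)\le H^z_\tau(y)$. Using \eqref{Sgrad},
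\begin{align*}
h_\tau(y)-h_\tau(x)&\le H^z_\tau(y)-H^{z+1}_\tau(x)\\
&\le S_\tau\bar h(y)-S_\tau\bar h(x)+C\varphi\min\big(1,(y-x)\tau^{-1/2}\big)+\tau^{1/4}T^{o(1)}.
\end{align*}
Decreasing steps give the matching lower bound. Since $S_\tau\bar h\in\C(A,0)$ and $\varphi\tau^{-\gamma/2}=\tau^{-3\alpha/8}$, this proves \eqref{onestep}.
\end{proof}

Two consequences will be used.
\begin{itemize}
\item \emph{If $h$ is regular, then so is $h_t$ for all $t\le2T$.} For $t$ below a small power of $T$ this follows from contraction and Lemma \ref{tails}. For larger $t$, Lemma \ref{tails} puts $h_s$ within $t^{1/4}T^{o(1)}$ of $\C(A'+\e/\log T,0)$ for all $s\le t$. We then apply Lemma \ref{heal} with $\tau=\lfloor t/2\rfloor$, starting at time $t-\tau'$.
\item In the same way, \emph{if $h\in\C(A',(KT)^\alpha)$, then $h_t$ is regular at $t=\lceil T^{1/4}\rceil$.}
\end{itemize}

\begin{lem}[One block]\label{block}
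Let $h$ be regular, let $T^{1/4}\le\tau\le T$, and put $R_\tau:=\Lambda(\tau)\tau^{1/2}\log^3T$. Then w.o.p.\ $\max_{s\le\tau}|Q_s|\le R_\tau$. Moreover, for $t\le\tau$,
\[
\phi_\theta(h_t-S_th)=\Delta+r,\qquad\text{with }\|r\|\le2T^{1/4-\kappa}\text{ w.o.p.}
\]
Here $\Delta$ is $\F_t$-measurable and $\|\Delta\|\le\LL(\tau)\tau^{1/4}\log^4T$ surely. Given $\F_0$, the field $\Delta$ is centered, and its restrictions to sets at distance more than $CR_\tau$ are independent.
\end{lem}

\begin{proof}
Each time the particle has moved by more than $\Lambda(\tau)\tau^{1/2}$, apply (L) afresh. This is allowed because w.o.p.\ the profile lies in $\C(A_T,\tau^\alpha)$ at all times. W.o.p.\ there are at most $\log^2T$ such moves, which proves the first claim.

Next, resample one variable $(\zeta,\xi)_{s,y}$ with $s\ge0$. At time $s+M+1$ the two profiles are regular, and they differ only near $y$, by $O(\log T)$. From then on they see the same noise. Interpolate between them and apply the first claim. This shows that the effect on $h_t(x)$ is negligible if $|x-y|>CR_\tau$.

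By the Efron--Stein inequality, $\phi_\theta(h_t(x)-S_th(x))$ therefore differs negligibly from its conditional expectation given $\F_0$ and the noise within distance $CR_\tau$ of $x$. By Lemma \ref{tails} and contraction, it differs from $r_t(h)(x)$ by at most $C\LL(\tau)\tau^{1/4}\log^3T$ w.o.p. At integer $x$, define $\Delta(x)$ by centering the local conditional expectation, truncating it, and centering again. The bound on $r$ follows from (M). Passing to real $x$ costs only $T^{o(1)}$.
\end{proof}

Since $|\theta|T^{1/2}\le T^{1/4-b/2}$, a Taylor expansion in $\theta$ and (V) give
\begin{gather}
h_t-P_th-ct=\Delta+O_\prec(T^{1/4-b/2}),\label{linblock}\\
\Cov(\Delta(z),\Delta(z')\,|\,\F_0)=\sigma^2\mathsf C_t(z-z')+O_\prec(T^{1/2-b/4}).\label{covblock}
\end{gather}
Suppose $f$ is $\F_0$-measurable, with $\int|f|\le C$ and $\|f\|\le Cs^{-1/2}$. Cut space into intervals of length $CR_\tau$ and apply Hoeffding's inequality. This shows that, given $\F_0$,
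\begin{equation}\label{subg}
\textstyle\int f\Delta\ \text{ is sub-Gaussian with variance parameter }\ C\LL(\tau)^2\tau^{1/2}(\log T)^8\min(1,R_\tau s^{-1/2}).
\end{equation}

Blocks are put together as follows. Take a partition $0=t_0<\dots<t_k=t$ (here and below $t_j$ denotes the points of a partition). Put $Z_j:=e^{\theta(h_{t_j}-ct_j)}$ and $\mathsf M_j:=\phi_\theta(h_{t_{j+1}}-S_{t_{j+1}-t_j}h_{t_j})$. As long as all arguments of $\phi$ lie in $[-1,1]$, we have $Z_{j+1}=(P_{t_{j+1}-t_j}Z_j)(1+\theta\mathsf M_j)$. Telescoping gives
\begin{equation}\label{duh}
\phi_\theta(h_t-S_th)(x)=\sum_{j<k}\int\mathsf p_{t-t_{j+1}}(x-y)\,\frac{P_{t_{j+1}-t_j}Z_j(y)}{P_tZ_0(x)}\,\mathsf M_j(y)\,dy .
\end{equation}
This identity also holds when $\theta=0$.

\begin{prop}[Longer times]\label{long}
Let $T\le H\le T^{1+\kappa/2}$ with $|\theta|H^{1/4}\le C$. Let $h$ be regular, and suppose that
\begin{equation}\label{slope}
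|\theta||h(x)-h(y)|\le T^{o(1)}\big(1+|x-y|H^{-1/2}\big).
\end{equation}
Then the following hold.
\begin{enumerate}
\item[(i)] The profile $h_t$ is regular for all $t\le H$.
\item[(ii)] W.o.p.\ $\|h_{t+s}-S_sh_t\|\le\frac14\LL(T)(s\vee T)^{1/4}$ whenever $t+s\le H$ and $s\le(|\theta|\LL(T))^{-4}$.
\item[(iii)] For $t\le H$, the difference $h_t-S_th$ is within $T^{1/4+o(1)}$ of a function with H\"older-$\frac12$ constant $T^{o(1)}$.
\end{enumerate}
For $H=KT$, the hypotheses hold for every regular $h$.
\end{prop}

\begin{proof}
Fix $D$, and take $\e$ small as in \eqref{diag}. Let $\mathfrak t$ be the first time at which $h_t\notin\mathcal R_\e$. Lemma \ref{block} applies to all blocks that start before $\mathfrak t$, outside an event of probability $T^{C-D}$. We prove (ii) and (iii) up to time $\mathfrak t$, and then show that $\mathfrak t>H$.

\step{Step 1. Proof of (ii).} Shift time so that $t=0$, and let $\tau=\lfloor T/K\rfloor$. If $s\le\tau$, use Lemma \ref{block}. Otherwise use \eqref{duh} with blocks of length between $\tau/3$ and $\tau$.

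Stop the sum once $Z_j/P_{t_j}Z_0$ leaves $[\frac12,\frac32]$ somewhere. Until then, the kernel multiplying $\mathsf M_j$ is at most $\frac32$ times
\[
\mathsf p_{s-t_{j+1}}(x-y)\,P_{t_{j+1}}Z_0(y)\big/P_sZ_0(x).
\]
This is a mixture of one-point densities of Brownian bridges. It has mass one and is at most $C\min(t_{j+1},s-t_{j+1})^{-1/2}$, whatever $Z_0$ is.

By \eqref{subg} and Azuma's inequality, the terms $\Delta_j$ contribute at most $\LL(\tau)\Lambda(\tau)s^{1/4}\log^CT$ w.o.p. This is $o(\LL(T)s^{1/4})$. The terms $r_j$ contribute at most $C(H/\tau)T^{1/4-\kappa}\le T^{1/4}$. Since $|\theta|\LL(T)s^{1/4}\le1$, the same bound at the intermediate times shows that the stopping does not occur.

\step{Step 2. Proof of (iii).} Let $s_*=\min(H,(|\theta|\LL(T))^{-4})$, which is at least $HT^{-o(1)}$. Iterating (ii) gives $\|h_t-S_th\|\le T^{o(1)}H^{1/4}$. So all the profiles in this step satisfy \eqref{slope}.

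For $t\ge T$, choose $t=u_0>u_1>\dots>u_m=0$ with $u_0-u_1=T$, with $u_i-u_{i+1}\le\min(t-u_i,s_*)$ for $i\ge1$, and with $m\le T^{o(1)}$. Then
\[
h_t-S_th=\sum_{i<m}\Big(S_{t-u_i}h_{u_i}-S_{t-u_i}\big(S_{u_i-u_{i+1}}h_{u_{i+1}}\big)\Big).
\]
The term $i=0$ is at most $T^{1/4+o(1)}$. For $i\ge1$, put $s=t-u_i$. By (ii) and \eqref{Sgrad}, the $i$th term is bounded by $s^{1/4}T^{o(1)}$ and its derivative by $s^{-1/4}T^{o(1)}$. Its H\"older-$\frac12$ constant is therefore $T^{o(1)}$. For $t<T$, (iii) follows directly from (ii).

\step{Step 3. Proof of (i).} We already know that w.o.p.\ $\mathfrak t>2T$. By (iii), $h_t\in\C(A'+\e/(2\log T),T^{1/4+\alpha/8})$ for all $t\le\mathfrak t\wedge H$. Apply Lemma \ref{heal} with $\tau=T$ at every starting time. It shows that w.o.p.\ $h_t\in\mathcal R_\e$ for $2T\le t\le\mathfrak t\wedge H$. Hence $\mathfrak t>H$ outside an event of probability $T^{C-D}$. Both $D$ and $\e$ were arbitrary.
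\end{proof}

\section{A Boltzmann--Gibbs principle without invariant measures}

Put $\RR:=\exp(\log^{2/5}T)$. Then $\RR=T^{o(1)}$, and $\RR$ dominates $\Lambda(T)\log^CT$.

\begin{defn}
An \textbf{observable of size $m$ at scale $s$} is a function $G(h)$ of the current profile, and possibly of the last $M$ time layers of $\zeta$, with the following properties. It is $C^1$ in $h$ and invariant under adding constants. It and its gradient grow at most polynomially in $T$ and in the increments of $h$. For regular $h$,
\[
G(h)\prec m,\qquad\text{and}\qquad\sum_{|y|>C\RR\sqrt s}|\partial G/\partial h(y)|\ \text{ is negligible.}
\]
We call $G$ \emph{symmetric} if it is invariant under reflecting $h$ and $\zeta$ together.
\end{defn}

Our sizes $m$ will lie between two powers of $T$. By (M) and Lemma \ref{block}, $r_T(h)(0)$ is a symmetric observable of size $T^{1/4-\kappa}$ at scale $T$. No useful bound on the gradient is part of the definition. The next lemma produces one.

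\begin{lem}[Smoothing by the noise]\label{feller}
Let $T^{1/4}\le s\le T$, and let $G$ be an observable of size $m$ at scale $s$. Then $\tilde G(h):=\E[G(h_s)|\F_0]$ is one as well. For regular $h$ and bounded $\F_0$-measurable $\psi$, up to a negligible multiple of $\|\psi\|$,
\[
D\tilde G(h)\psi\prec m\,s^{-1/4}\max_{|y|\le C\RR\sqrt s}|\psi(y)| .
\]
\end{lem}

\begin{proof}
The profile $h_s$ is regular, and the influence of distant sites is negligible by Lemma \ref{block}. So $\tilde G$ is an observable, and we may assume that $\psi$ is supported in $|y|\le C\RR\sqrt s$ and that $\|\psi\|\le1$.

Let $w_r$ be the derivative of $h_r$ in the direction $\psi$. Then $|w_r|\le1$, and $\sum_xw_r(x)^2\le C\RR\sqrt s$ w.o.p. Shifting each $\xi_r$, $r<s$, in the direction $w_{r+1}/s$ changes $h_s$ to first order by exactly $w_s$. Also, $w_{r+1}$ does not depend on $\xi_r$. Gaussian integration by parts gives
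\[
D\tilde G(h)\psi=\E\Big[G(h_s)\,\frac1s\sum_{r<s}\sum_xw_{r+1}(x)\xi_{r,x}\,\Big|\,\F_0\Big].
\]
The sum over $r$ is a martingale, so the weight has conditional second moment at most $C\RR s^{-1/2}$. Cauchy--Schwarz concludes the proof.
\end{proof}

\begin{lem}[The particle has small drift]\label{drift}
Let $h$ be regular, and let $\tau\in[T^{1/2},T]$ be a power of two. Then $\E[Q_\tau|\F_0]\prec T^{1/2-b/2}$.
\end{lem}

\begin{proof}
Let $\rho_s(h):=\E[h_s|\F_0]-P_sh-cs$, and let $\psi$ be the unit step carried by the particle. On the circle, $\psi$ is the indicator of a half circle, and we integrate only near the relevant end. Since $\int(P_s\psi-\psi)=0$,
\[
\E[Q_s|\F_0]=-\int D\rho_s(h)(x)\psi\,dx .
\]
We have $\rho_{2s}(h)=P_s\rho_s(h)+\E[\rho_s(h_s)|\F_0]$. By \eqref{linblock}, $\rho_s(h)(x)$ is the translate to $x$ of an observable of size $T^{1/4-b/2}$ at scale $s$.

By Lemma \ref{feller}, the derivative of $\E[\rho_s(h_s)(x)|\F_0]$ in the direction $\psi$ is $\prec T^{1/4-b/2}s^{-1/4}$. It is negligible for $|x|>C\RR\sqrt s$, because $\psi$ is then constant in the relevant window. Hence
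\[
\E[Q_{2s}|\F_0]-\E[Q_s|\F_0]\prec T^{1/4-b/2}s^{1/4}.
\]
Sum over dyadic $s$ from about $T^{1/2}$ up to $\tau$. At the smallest scale, $Q_s\prec T^{1/4}$ by Lemma \ref{block}.
\end{proof}

Let $X_t$ be the solution of $\partial_tX=\nu\partial_x^2X+\sigma\dot W$ with $X_0=0$. Its covariance is $\sigma^2\mathsf C_t$ up to negligible terms, and its H\"older-$\frac12$ constant on the lattice is $T^{o(1)}$. Let $I:=[-\RR^2\sqrt T,\RR^2\sqrt T]$.

\begin{lem}[Gaussian approximation]\label{gauss}
Let $h$ be regular and $T\le t\le KT$. Given $\F_0$, w.o.p.\ one can couple $h_t$ with $X_t$ so that
\[
\E\max_{x\in I\cap\mathbb Z}|h_t(x)-P_th(x)-ct-X_t(x)|\le K^{-2}T^{1/4}.
\]
\end{lem}

\begin{proof}
Put $s_1=TK^{-20}$, and use blocks of length about $\tau=TK^{-C_0}$, where $C_0$ is a large absolute constant. By Proposition \ref{long} and \eqref{linblock},
\begin{equation}\label{linduh}
h_t=P_th+ct+\sum_jP_{t-t_{j+1}}\Delta_j+O_\prec\big((t/\tau)T^{1/4-b/2}\big).
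\end{equation}
The field $X_t$ has the same decomposition, with independent Gaussian blocks and no error term.

By \eqref{subg}, the blocks with $t-t_{j+1}<s_1$ contribute $\prec s_1^{1/4}=K^{-5}T^{1/4}$. The sum of the other blocks has derivative $\prec s_1^{-1/4}$. The same is true for $X_t$. It thus suffices to couple the sums over these other blocks at $d\le K^{11}$ points of $I$ with spacing $\sqrt{s_1}$.

Divided by $T^{1/4}$, these sums are martingales in $\mathbb R^d$ with at most $CK^{C_0+1}$ increments. By \eqref{subg}, each coordinate of an increment is $\prec K^{5-C_0/2}$. By \eqref{covblock}, the conditional covariances of corresponding increments differ by $O_\prec(T^{-b/4})$, and the Gaussian ones are deterministic.

Take a $1$-Lipschitz function on $(\mathbb R^d,\ell^\infty)$ and mollify it at scale $K^{-3}$. Its second and third derivatives are then at most $K^C$, with $C$ independent of $C_0$. Lindeberg's replacement argument shows that its expectations under the two laws differ by
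\[
O(K^{-3})+O_\prec\big(K^{C+C_0}T^{-b/4}+K^{C-C_0/2}\big).
\]
Choose $C_0$ large and recall that $\alpha\ll a\ll b$. Kantorovich duality gives the coupling.
\end{proof}

Define two symmetric observables of size $1$ at scale $T$:
\[
\mathsf D_1(h):=T^{-1/2}\big(P_T(h^2)-(P_Th)^2\big)(0),\qquad\mathsf D_2(h):=T^{3/4}\partial_x^2P_Th(0).
\]

\begin{thm}[Boltzmann--Gibbs principle]\label{BG}
Let $G$ be a symmetric observable of size $m$ at scale $T$. There are deterministic numbers $b_*,b_0,b_1,b_2\prec m$ such that for all regular $h$ and $T\le t\le KT$,
\begin{align}
\E[G(h_t)|\F_0]-b_*&\prec m(T/t)^{1/4},\label{BG0}\\
\E\big[(G-b_0-b_1\mathsf D_1-b_2\mathsf D_2)(h_t)\,\big|\,\F_0\big]&\prec m\,T/t.\label{BG2}
\end{align}
\end{thm}

\begin{proof}
By Proposition \ref{long}, $G(h_t)\prec m$. So we may assume $t\ge T^{1+C\alpha}$ with $C$ large. Put $s=t-T$ and $\delta=(T/t)^{1/4}$.

\step{Step 1. Reduction to the Gaussian field.} Changing the past values of $\zeta$ changes $h_M$ by $O(1)$, and does not affect the later environment. By Lemma \ref{feller}, applied from time $M$, it changes $\E[G(h_T)|\F_0]$ by $O_\prec(mT^{-1/4})$. So we may work with the average of this quantity over the past, which we call $\tilde G(h)$.

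The function $\tilde G$ is reflection invariant. Between regular profiles it is Lipschitz for the sup norm on $I$, with constant $\prec mT^{-1/4}$ and up to negligible errors. Lemma \ref{gauss} gives
\[
\E[G(h_t)|\F_0]=\E\big[\tilde G(P_sh+X_s)\,\big|\,\F_0\big]+O_\prec(mK^{-2}).
\]
Let $\chi_1(y)$ and $\chi_2(y)$ be $T^{-1/4}y$ and $\frac12T^{-3/4}y^2$, multiplied by a smooth even cutoff which equals one on $I$ and vanishes outside $2I$. Define
\[
\Gamma_s(p,k):=\E\,\tilde G(X_s+p\chi_1+k\chi_2).
\]
For regular $h$, put $p(h)=T^{1/4}\partial_xP_sh(0)$ and $k(h)=T^{3/4}\partial_x^2P_sh(0)$. Then $p(h)\prec\delta$ and $k(h)\prec\delta^3$. On $I$, the function $P_sh-P_sh(0)$ differs from $p(h)\chi_1+k(h)\chi_2$ by $O_\prec(T^{1/4}\delta^5)$. Therefore
\begin{equation}\label{toGamma}
\E[G(h_t)|\F_0]=\Gamma_s(p(h),k(h))+O_\prec(m\delta^4).
\end{equation}

\step{Step 2. Taylor expansion.} Adding $\chi_i$ to $X_s$ amounts to shifting $\dot W$, during the last $T$ units of time, by $\sigma^{-1}(\partial_r-\nu\partial_x^2)(r\chi_i/T)$, $0\le r\le T$. This shift has $L^2$ norm $T^{o(1)}$. By the Cameron--Martin formula, the derivatives of $\Gamma_s$ of order at most four are $\prec m$ for $|p|,|k|\le2$.

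By reflection symmetry, $\Gamma_s$ is even in $p$. Let $q_s=\gamma_0+\gamma_1p^2+\gamma_2k$ consist of the corresponding three terms of its Taylor series at $0$. The next terms are $p^4$, $p^2k$ and $k^2$. So
\begin{equation}\label{taylor}
\Gamma_s(p,k)=q_s(p,k)+O_\prec(m\delta^4)\qquad\text{for }p\prec\delta,\ k\prec\delta^3 .
\end{equation}

\step{Step 3. Dependence on $s$.} In law, $X_{KT}=X_s+P_sX'$, where $X'$ is an independent copy of $X_{KT-s}$. The profile $X'$ is regular, and $p(X')$, $k(X')$ are centered. As in Step 1,
\[
\Gamma_{KT}(p,k)=\E\,\Gamma_s\big(p+p(X'),k+k(X')\big)+O_\prec(m\delta^5).
\]
Apply \eqref{taylor} to both sides. For $|p|\le\delta$ and $|k|\le\delta^3$, we get
\begin{equation}\label{qq}
q_{KT}(p,k)=q_s(p,k)+\gamma_1\E\,p(X')^2+O_\prec(m\delta^4).
\end{equation}
Together with \eqref{toGamma}, this proves \eqref{BG0} with $b_*=q_{KT}(0,0)$.

Now suppose that $q_{KT}=0$. Then \eqref{qq} gives $\gamma_1\prec m\delta^2$ and $\gamma_2\prec m\delta$, and hence $\gamma_0\prec m\delta^4$. By \eqref{toGamma} and \eqref{taylor}, $\E[G(h_t)|\F_0]\prec m\delta^4$.

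\step{Step 4. Choice of the coefficients.} The map $G\mapsto q_{KT}$ is linear. By Lemma \ref{gauss}, $\tilde{\mathsf D}_i(h)=\E\mathsf D_i(P_Th+X_T)+O_\prec(K^{-2})$ for regular $h$. By the Cameron--Martin formula, this error contributes $O_\prec(K^{-2})$ to the Taylor coefficients.

Up to such errors, the polynomials $q_{KT}$ attached to $1$, $\mathsf D_1$ and $\mathsf D_2$ are therefore
\[
1,\qquad\mathsf k+2\nu p^2,\qquad k,
\]
where $\mathsf k\prec1$ is a constant. So there are unique $b_0,b_1,b_2$ for which the polynomial of $G-b_0-b_1\mathsf D_1-b_2\mathsf D_2$ vanishes, and they are $\prec m$. Step 3 now gives \eqref{BG2}.
\end{proof}

The numbers $b_i$ are obtained from an invertible linear system whose entries are expectations over a finite time. For the observables used below, they are continuous in $(\Phi,\pi)$ by dominated convergence.

\section{Proof of the renormalization step}

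\begin{proof}[Proof of Proposition \ref{step}]
The data to be treated lie in $\C(A',(KT)^\alpha)$. For (M), (V) and (B), contraction lets us replace them by data in $\C(A',0)$, which are regular. This changes all heights by at most $(KT)^\alpha$, which is far below the required precision. Statements (B) and (L) for $t\le T$ are inherited, since $A'\le A_T$.

\step{Step 1. Verification of (B) and (L).} For $t\in(T,KT]$, statement (B) with the improved constants follows from Proposition \ref{long}(ii).

For (L), first wait until time $\lceil T^{1/4}\rceil$. The particle moves by at most that amount, and the profile becomes regular. It then stays regular by Proposition \ref{long}. Use blocks whose length $\tau$ is a power of two comparable to $T/K$. In each block the displacement is at most $R_\tau$ w.o.p., and its conditional mean is $\prec T^{1/2-b/2}$ by Lemma \ref{drift}. There are $O(K^2)$ blocks. By Azuma's inequality, w.o.p.
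\[
\max_{s\le t}|Q_s|\le\Lambda(\tau)t^{1/2}\log^5T+O_\prec(K^2T^{1/2-b/2})\le\tfrac12\Lambda(t)t^{1/2}.
\]

\step{Step 2. Choice of $c',\theta',\nu'$.} Consider
\[
c'=c+a_0T^{-3/4},\qquad\theta'=\theta+a_1T^{-1/4},\qquad\nu'=\nu+a_2,\qquad\text{with }a_i\prec T^{-\kappa}.
\]
Let primes denote objects built from these parameters. For regular $h$, a Taylor expansion gives
\[
S'_Th(0)-S_Th(0)=T^{1/4}\big(a_0+\tfrac12a_1\mathsf D_1+a_2\mathsf D_2\big)+O_\prec(T^{1/4-\kappa-b/2}).
\]
Let $y=h_T(0)-S_Th(0)$, so that $y\prec T^{1/4}$. Then
\[
\phi_{\theta'}(y)-\phi_\theta(y)=\tfrac12(\theta'-\theta)y^2+O_\prec(T^{1/4-\kappa-b/2}).
\]
By (V) and \eqref{linblock}, $\E[y^2|\F_0]=\sigma^2\mathsf C_T(0)+O_\prec(T^{1/2-b/4})$. Writing $\mathsf k':=\sigma^2T^{-1/2}\mathsf C_T(0)$, we obtain
\begin{equation}\label{rprime}
r_T'(h)(0)=r_T(h)(0)-T^{1/4}\big(a_0-\tfrac12a_1\mathsf k'+\tfrac12a_1\mathsf D_1+a_2\mathsf D_2\big)+O_\prec(T^{1/4-\kappa-b/4}).
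\end{equation}
A cruder version of the same expansion gives $r'_s(h)\prec T^{1/4-\kappa}$ for all $s\le T$.

Apply Theorem \ref{BG} to $G=r_T(\cdot)(0)$, with $m=T^{1/4-\kappa}$. Choose $a_2$, $a_1$ and $a_0$ so that the term subtracted in \eqref{rprime} equals $b_0+b_1\mathsf D_1+b_2\mathsf D_2$. Then $a_i\prec T^{-\kappa}$, which gives the first bound in \eqref{incr}. It also gives $|\theta'|\le(KT)^{-1/4-b/2}$. By \eqref{BG2} and translation invariance,
\begin{equation}\label{decay}
\E\big[r'_T(h_{jT})(x)\,\big|\,\F_0\big]\prec T^{1/4-\kappa}j^{-1},\qquad1\le j\le K .
\end{equation}
Passing from integer to real $x$ costs only $O_\prec(T^{-1/4})$.

\step{Step 3. Verification of (M).} Let $t\le KT$. Use \eqref{duh} with the new parameters and with blocks of length $T$, the last one possibly shorter. By Proposition \ref{long}, the identity holds w.o.p., and the ratio in it is $1+O_\prec(K^{1/4}T^{-b/2})$ in $L^1(\mathsf p_{t-t_{j+1}})$.

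This ratio is $\F_{t_j}$-measurable. So on taking expectations we may first replace $\mathsf M_j$ by its conditional mean, which is a residual of size $\prec T^{1/4-\kappa}$. We may then replace the ratio by $1$, at a total cost $O_\prec(K^{5/4}T^{-b/2}T^{1/4-\kappa})$. Bound the first and last blocks directly and the others by \eqref{decay}. This gives
\[
r'_t(h)(0)\prec T^{1/4-\kappa}\Big(1+\sum_{j\le K}j^{-1}\Big).
\]
The required bound is $K^{1/4-\kappa}T^{1/4-\kappa}$. It follows because $\alpha\ll a$.

\step{Step 4. Verification of (V).} Let
\[
G(h):=\sum_{|y|\le\RR\sqrt T}\Big(\Cov(h_T(0),h_T(y)\,|\,\F_0)-\sigma^2\mathsf C_T(y)\Big).
\]
By (V) and Lemma \ref{block}, this is a symmetric observable of size $T^{1-b/4}$ at scale $T$. Take $b_*$ from \eqref{BG0}, and set $\sigma'^2:=\sigma^2+b_*/T$. This gives the second bound in \eqref{incr}.

Use \eqref{linduh} with the blocks of Step 3. The terms of the sum are orthogonal. By \eqref{covblock}, the conditional covariance of $\Delta_j$ is the Gaussian one plus an error $\mathcal E_j(z,z')\prec T^{1/2-b/4}$. This error is negligible for $|z-z'|>\RR\sqrt T$. The Gaussian parts add up to $\sigma^2\mathsf C_t$. Thus, with $s_j=t-t_{j+1}$,
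\[
\Cov(h_t(0),h_t(y))=\sigma^2\mathsf C_t(y)+\sum_j\iint\mathsf p_{s_j}(z)\,\mathsf p_{s_j}(y-z')\,\E\mathcal E_j(z,z')\,dz\,dz'+O_\prec(K^2T^{1/2-b/2}).
\]
The first block, and the blocks with $s_j<T$, contribute $\prec T^{1/2-b/4}$.

For the other blocks, replace $\mathsf p_{s_j}(y-z')$ by $\mathsf p_{s_j}(y-z)$. The integral of $\mathcal E_j$ over $z'$ is a translate of $G(h_{t_j})$, up to $O_\prec(T^{1-b/2})$. By \eqref{BG0}, the $j$th term equals
\[
b_*\mathsf p_{2s_j}(y)+O_\prec\Big(T^{1/2-b/4}\big(T/s_j+(T/s_j)^{1/2}j^{-1/4}\big)\Big).
\]
Summing over $j$, the covariance is $\sigma'^2\mathsf C_t(y)+O_\prec(K^{1/4}T^{1/2-b/4})$. Replacing $\nu$ by $\nu'$ in $\mathsf C_t$ costs less than this error. The total error is below $(KT)^{1/2-b/4}$, as required.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{mr}]
We first construct $\lambda,\nu,\sigma$ and prove (b) and (c). We then prove (a).

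\step{Step 1. The iteration.} For every large $T$, the rule $\Phi_*$ is flat at scale $T$ with parameters $(c_*,0,\nu_*,\sigma_*)$, with room to spare in each inequality. This follows from Definition \ref{EW}; in (M) and (V) use \eqref{crude} for $t\le T^{1/8}$.

Fix a large $T_0$. Flatness at scale $T_0$ involves finitely many times and, modulo constants, a compact set of data in a finite light cone. It therefore holds with the same parameters $\pi_0$ on a neighborhood $\mathcal U$ of $\Phi_*$.

For $\Phi\in\mathcal U$, put $T_{n+1}=\lceil T_n^a\rceil T_n$. Define $\pi_{n+1}$ from $\pi_n$ by Proposition \ref{step}, for as long as $|\theta_n|\le T_n^{-1/4-b}$. The increments \eqref{incr} are summable, so the parameters stay in the fixed ball.
\begin{itemize}
\item If the iteration stops at level $n$, set $(\lambda,\nu,\sigma)(\Phi):=(\nu_n\theta_n,\nu_n,\sigma_n)$.
\item If it never stops, set $\lambda(\Phi):=0$, and let $\nu(\Phi),\sigma(\Phi)$ be the limits of $\nu_n,\sigma_n$.
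\end{itemize}
At each level $n$ that is reached, \eqref{incr} gives
\begin{equation}\label{cauchy}
|\theta_n-\lambda(\Phi)/\nu(\Phi)|\le2T_n^{-1/4-\kappa/2},\qquad|\nu_n-\nu(\Phi)|+|\sigma_n-\sigma(\Phi)|\le CT_n^{-b/8}.
\end{equation}

\step{Step 2. Proof of (b).} Suppose the iteration never stops. For $t\in(T_n,T_{n+1}]$, use flatness at scale $T_{n+1}$ and the last sentence of Proposition \ref{step}. Replace the parameters by their limits, using \eqref{incr}, and use \eqref{linblock} for the mean. Since $T_{n+1}\le2t^{1+a}$, all four bounds of Definition \ref{EW} follow with exponent $\alpha$.

By \eqref{cauchy}, if $|\theta_n|\ge\frac12T_n^{-1/4-b}$ at some level, then $\lambda(\Phi)$ is nonzero and has the sign of $\theta_n$. Each $\pi_n$ is continuous in $\Phi$. It follows that $\{\lambda>0\}$ and $\{\lambda<0\}$ are open. It also follows that if $\lambda(\Phi)=0$, then for each $n$ all rules close enough to $\Phi$ reach level $n$. Continuity at $\Phi$ then follows from \eqref{cauchy}.

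\step{Step 3. Proof of (c).} Let $T=T_n$ be a level that is reached, and write $\theta=\theta_n$. Let $h^\pm$ and $h^0$ be the solutions started from $\pm T^{1/4}\cos(xT^{-1/2})$ and from $0$. Put
\[
\mathcal I:=\E\big[h^+_T(0)+h^-_T(0)-2h^0_T(0)\big].
\]
Expand (M) to second order in $\theta$ for the three solutions. By (V), the terms $\frac\theta2\E y^2$ coming from $\phi_\theta$ cancel up to $o(\theta T^{1/2})$. What remains is
\[
\mathcal I=\theta T^{1/2}\big(\Var\cos(\sqrt{2\nu_n}\,\mathcal N)+o(1)\big)+O(T^{1/4-\kappa}),
\]
where $\mathcal N$ is a standard Gaussian. For $\Phi_*$ we have $\mathcal I=O(T^{1/4-\kappa})$, and for a rule with up-down symmetry we have $\mathcal I=0$. In both cases $|\theta_n|\le CT_n^{-1/4-\kappa}$, so the iteration never stops.

\step{Step 4. The setting for (a).} Write $N=N_k$. Since $\lambda(\Phi_k)\to0$, the level at which the iteration stops tends to infinity, or is infinite. Let $n$ be the last level reached for which $T:=T_n$ satisfies $T^{1+b}\le N$.

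If level $n+1$ is reached, then $N\le T^{1+2b}$. Otherwise $N\le C\lambda(\Phi_k)^{-4}\le CT^{1+4b}$. So in both cases
\[
T^{1+b}\le N\le CT^{1+4b}.
\]
Use the parameters $\pi_n$, and put $c_k:=c_n$ and $\beta:=N^{-1/4}$. By \eqref{cauchy},
\[
\vartheta:=\theta/\beta\to\bar\lambda/\bar\nu,\qquad\nu\to\bar\nu,\qquad\sigma\to\bar\sigma .
\]
Admissible data are regular and satisfy \eqref{slope}. So Proposition \ref{long} applies with $H$ equal to any fixed multiple of $N$.

Let $t_j=jT$, and put $U_j:=\vartheta^{-1}\big(e^{\theta(h_{t_j}-ct_j)}-1\big)$. When $\theta=0$ this means $\beta(h_{t_j}-ct_j)$. By Lemma \ref{block}, w.o.p.
\begin{equation}\label{U}
U_l=P_{t_l}U_0+\beta\sum_{j<l}P_{t_l-t_{j+1}}\big[(1+\vartheta P_TU_j)(\Delta_j+r_j)\big].
\end{equation}
Set $r_j$ to zero when it violates its bound. Set $\Delta_j$ to zero when \eqref{covblock} fails, which is an $\F_{t_j}$-measurable event. Then \emph{define} $U$ by \eqref{U}. This changes nothing w.o.p.

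\step{Step 5. Tightness.} There are $J\le CT^{4b}$ blocks. We have $\beta\sum_j\|r_j\|\le T^{-\kappa/2}$ and $\beta\|\Delta_j\|\le T^{-b/8}$. By \eqref{covblock}, the finite range of $\Delta_j$ and Schur's test,
\[
\Var\Big(\int f\Delta_j\,\Big|\,\F_{t_j}\Big)\le CT\int f^2 .
\]
Fix $q\ge64$, so that $J^{1/q}T^{-b/8}\le CT^{-b/16}$. Let $u_j:=\sup_xe^{-C_1|x|/\sqrt N}\|1+|U_j(x)|\|_{L^q}$, with $C_1$ large enough that $u_0\le C$. Rosenthal's inequality applied to \eqref{U} gives
\[
u_l^2\le C+C\sum_{j<l}\frac{T}{\sqrt{N(t_l-t_j)}}\,u_j^2+o(1)\max_{j<l}u_j^2 .
\]
By Gronwall's lemma, $u_l\le C$.

View $U$ as a function of the macroscopic variables $(t_l/N,x/\sqrt N)$. Apply the same argument to differences of heat kernels. On compact sets, the increments of $U_l-P_{t_l}U_0$ over a parabolic distance $\varrho$ then have $L^q$ norm at most $C\varrho^{1/2}+CT^{-b/16}$. Kolmogorov's chaining argument thus controls the modulus of continuity down to $\varrho=T^{-b/8}$.

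Below that distance, Proposition \ref{long}(ii) and (iii) show that $\beta(h_t-ct)$ oscillates by $o(1)$ w.o.p., also at times that are not multiples of $T$. Hence $U$ is tight for locally uniform convergence, and its limit points are continuous.

\step{Step 6. Identification of the limit.} Let $\mathsf U$ be a limit point, and let $f\in C_c^\infty(\mathbb R)$. Test the recursion
\[
U_{j+1}=P_TU_j+\beta(1+\vartheta P_TU_j)(\Delta_j+r_j)
\]
against $N^{-1/2}f(x/\sqrt N)$. The terms $r_j$ vanish in the limit. The terms $\Delta_j$ form a martingale with vanishing jumps. To compute its bracket, use \eqref{covblock}, the identity $\int\mathsf C_T=T$, and equicontinuity. The moment bounds of Step 5 let us pass to the limit, and show that
\[
\langle\mathsf U_t,f\rangle-\langle\mathsf U_0,f\rangle-\bar\nu\int_0^t\langle\mathsf U_s,f''\rangle ds
\]
is a martingale with bracket $\bar\sigma^2\int_0^t\langle(1+\bar\vartheta\mathsf U_s)^2,f^2\rangle ds$, where $\bar\vartheta=\bar\lambda/\bar\nu$.

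This is the martingale problem for $\partial_t\mathsf U=\bar\nu\partial_x^2\mathsf U+\bar\sigma(1+\bar\vartheta\mathsf U)\dot W$. It has a unique solution in law among processes whose moments grow at most exponentially in space; see \cite{BG}. If $\bar\vartheta=0$, then $\mathsf U$ is the claimed Gaussian limit. Otherwise $1+\bar\vartheta\mathsf U$ solves the multiplicative stochastic heat equation started from $e^{\bar\vartheta\mathfrak h_0}$, and is strictly positive by \cite{Mue}. In that case the rescaled height converges to $\bar\vartheta^{-1}\log(1+\bar\vartheta\mathsf U)$, which is the Hopf--Cole solution of \eqref{kpz}.
\end{proof}

Finally we check that $\lambda$ takes both signs near $\Phi_*=\frac18(u+u')$. Let $\chi$ be smooth and odd, with $0\le\chi'\le1$, $|\chi|\le\frac14$, and $\chi(z)=z$ near $0$. Define
\[
\Phi_\beta(u,u'):=\beta^{-1}\log\big(\tfrac34+\tfrac18e^{\chi(\beta u)}+\tfrac18e^{\chi(\beta u')}\big).
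\]
These rules satisfy Assumption \ref{ass}, and $\Phi_\beta\to\Phi_*$ as $\beta\to0$. As long as the gradients of $h$ are $o(1/|\beta|)$, the field $e^{\beta h}$ is the partition function of a directed polymer with IID Gaussian weights.

Suppose that $\lambda(\Phi_\beta)=0$ along a sequence $\beta\to0$. Start from flat data and take $N=\beta^{-4}$. By Proposition \ref{long}, w.o.p.\ the cutoff $\chi$ is never active in the relevant region. By Theorem \ref{mr}(a), the free energy would then converge to the Gaussian field with $\bar\lambda=0$. This contradicts the convergence of the partition function to the multiplicative stochastic heat equation \cite{AKQ,CSZ}.

So $\lambda(\Phi_\beta)\ne0$ for all small $\beta\neq0$. Every step of our construction commutes with $h\mapsto-h$, and therefore $\lambda(\Phi_{-\beta})=-\lambda(\Phi_\beta)$.

\begin{thebibliography}{LLWZ}
\bibitem[AC]{AC} A. Adhikari and S. Chatterjee. An invariance principle for the 1D KPZ equation. \emph{Ann. Probab.} 52 (2024).
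\bibitem[AKQ]{AKQ} T. Alberts, K. Khanin and J. Quastel. The intermediate disorder regime for directed polymers in dimension $1+1$. \emph{Ann. Probab.} 42 (2014).
\bibitem[AL]{AL} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40 (1987).
\bibitem[BG]{BG} L. Bertini and G. Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} 183 (1997).
\bibitem[BK]{BK} J. Bricmont and A. Kupiainen. Random walks in asymmetric random environments. \emph{Comm. Math. Phys.} 142 (1991).
\bibitem[CSZ]{CSZ} F. Caravenna, R. Sun and N. Zygouras. Polynomial chaos and scaling limits of disordered systems. \emph{J. Eur. Math. Soc.} 19 (2017).
\bibitem[CQR]{CQR} I. Corwin, J. Quastel and D. Remenik. Renormalization fixed point of the KPZ universality class. \emph{J. Stat. Phys.} 160 (2015).
\bibitem[DS]{DS} P. Devillard and H. Spohn. Universality class of interface growth with reflection symmetry. \emph{J. Stat. Phys.} 66 (1992).
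\bibitem[DGP]{DGP} J. Diehl, M. Gubinelli and N. Perkowski. The Kardar--Parisi--Zhang equation as scaling limit of weakly asymmetric interacting Brownian motions. \emph{Comm. Math. Phys.} 354 (2017).
\bibitem[EL]{EL} K. D. Elworthy and X.-M. Li. Formulae for the derivatives of heat semigroups. \emph{J. Funct. Anal.} 125 (1994).
\bibitem[GJ]{GJ} P. Gon\c calves and M. Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212 (2014).
\bibitem[GP]{GP} M. Gubinelli and N. Perkowski. Energy solutions of KPZ are unique. \emph{J. Amer. Math. Soc.} 31 (2018).
\bibitem[Hai]{Hai} M. Hairer. Renormalisation of parabolic stochastic PDEs. arXiv:1803.03044.
\bibitem[HQ]{HQ} M. Hairer and J. Quastel. A class of growth models rescaling to KPZ. \emph{Forum Math. Pi} 6 (2018).
\bibitem[HS]{HS} M. Hairer and H. Shen. A central limit theorem for the KPZ equation. \emph{Ann. Probab.} 45 (2017).
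\bibitem[HX]{HX} M. Hairer and W. Xu. Large-scale limit of interface fluctuation models. \emph{Ann. Probab.} 47 (2019).
\bibitem[KPP]{KPP} A. Kolmogorov, I. Petrovskii and N. Piskunov. \'Etude de l'\'equation de la diffusion avec croissance de la quantit\'e de mati\`ere et son application \`a un probl\`eme biologique. \emph{Bull. Univ. \'Etat Moscou} A1 (1937).
\bibitem[KWX]{KWX} F. Kong, H. Wang and W. Xu. Hairer--Quastel universality for KPZ: polynomial smoothing mechanisms, general nonlinearities and Poisson noise. arXiv:2403.06191.
\bibitem[KS]{KS} J. Krug and H. Spohn. Mechanism for rough-to-rough transitions in surface growth. \emph{Phys. Rev. Lett.} 64 (1990).
\bibitem[KM]{KM} A. Kupiainen and M. Marcozzi. Renormalization of generalized KPZ equation. \emph{J. Stat. Phys.} 166 (2017).
\bibitem[LLWZ]{LLWZ} D.-Z. Liu, F. Luo, T. Wu and Y. Zong. Subcritical limits of a 1D KPZ growth surface with finite moments. arXiv:2609.08308.
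\bibitem[Mue]{Mue} C. Mueller. On the support of solutions to the heat equation with noise. \emph{Stochastics Stochastics Rep.} 37 (1991).
\bibitem[Par]{Par} S. Parekh. Intermediate disorder for directed polymers with space-time correlations. arXiv preprint (2025).
\bibitem[Yang]{Yang} K. Yang. KPZ equation from a class of nonlinear SPDEs in infinite volume. arXiv:2507.10545.
\end{thebibliography}
\end{document}
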